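# The Brunet–Derrida–Mueller–Munier conjectures for the N-BBM and for mean-field synchronization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study branching Brownian motion with selection of the $N$ rightmost particles, and the mean-field synchronization model of Manita and Shcherbakov. For both we prove three predictions of Brunet, Derrida, Mueller and Munier: the $\log\log N/\log^3N$ correction to the speed, the asymptotics of the diffusion constant, and convergence of the genealogy to the Bolthausen–Sznitman coalescent. We also compute the next term of the speed. The initial configuration is arbitrary.

## 1. Models and results

Let $N$ particles move on $\mathbb R$ as independent Brownian motions with generator $\partial_x^2$. At total rate $N$, a uniformly chosen particle $i$ splits in two. One of the $N+1$ particles is then removed, by one of two rules.

* **N-BBM.** Remove the leftmost particle.
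* **MS.** Choose $j$ uniformly among the $N$ old particles. Remove $j$ if $x_j<x_i$, and otherwise remove the new copy of $i$.

In MS, each particle picks a partner at rate one and jumps to it if the partner is ahead. Up to reflection, this is the model of Manita and Shcherbakov [MS], with Brownian motions in place of their diffusively rescaled walks. They proved that the hydrodynamic limit is the KPP equation and that the finite system has an asymptotic speed, which they did not evaluate.

Following [BD], Brunet, Derrida, Mueller and Munier [BDMM1, BDMM2] predicted for such systems that
$$v_N\approx2-\frac{\pi^2}{\log^2N}+\frac{6\pi^2\log\log N}{\log^3N},\qquad D_N\sim\frac{2\pi^4}{3\log^3N},$$
where $v_N$ is the speed and $D_N$ the diffusion constant. They also predicted a Bolthausen–Sznitman genealogy on the time scale $\log^3N$.

### Previous results

* Bérard and Gouéré [BG] proved the first speed correction for branching random walks with selection. Mercer [Me] obtained it for the N-BBM and rank-based variants. The error in these results is $o(\log^{-2}N)$.
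* For the noisy KPP equation, Mueller, Mytnik and Quastel [MMQ] obtained the error $O(\log\log N/\log^3N)$, without its coefficient.
* For MS, Groisman, Jonckheere and Martínez [GJM] proved that $v_N\to2$. See [BaSt] for a version with jumps.
* Maillard [Ma] proved a Lévy limit for the N-BBM over times of order $\log^3N$, from a special i.i.d. initial condition. He lists longer times, other initial conditions and the genealogy as open. His theorem does not determine $v_N$ or $D_N$.
* Berestycki, Berestycki and Schweinsberg [BBS] obtained the Bolthausen–Sznitman genealogy for independent particles absorbed at a line. The problem for the N-BBM is recorded as open in [PRT].
* Berestycki and Tough [BT] proved that the stationary profile of the N-BBM tends to the minimal travelling wave.

### New results

Let $\varphi$ be the critical KPP wave, normalized by
$$\varphi''+2\varphi'+\varphi(1-\varphi)=0,\quad \varphi(-\infty)=1,\quad \varphi(z)=(z+b)e^{-z}+O(z^2e^{-2z})\quad(z\to\infty).$$
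This classical expansion may be differentiated, and it defines the constant $b$. Let $\gamma$ be Euler's constant and $\Psi=\Gamma'/\Gamma$. Put
$$L=\log N+3\log\log N,\qquad \theta_N=\frac{L^3}{2\pi^2},\qquad a=\begin{cases}\gamma+b-\log(2\pi^2)&\text{(N-BBM)},\\ \gamma+2b-1-\log(2\pi^2)&\text{(MS)}.\end{cases}$$
Write $X_{(1)}\ge\dots\ge X_{(N)}$ for the ordered positions. For fixed $N$, set
$$v_N=\lim_{t\to\infty}X_{(1)}(t)/t,\qquad D_N=\lim_{t\to\infty}\operatorname{Var}X_{(1)}(t)/t.$$

**Theorem.** In both models, for arbitrary initial configurations, the following hold as $N\to\infty$.

1. **Speed.**
$$v_N=2-\frac{\pi^2}{(\log N+3\log\log N+a)^2}+O\big((\log N)^{-3-1/200}\big).$$
2. **Diffusion constant.** $D_N\sim 2\pi^4/(3\log^3N)$.
3. **Genealogy.** Let $t_N/\theta_N\to\infty$, and sample $n$ particles uniformly at time $t_N$. Let $\Pi_N(r)$ group them by their ancestors at time $t_N-r\theta_N$. Then $\Pi_N$ converges in finite-dimensional distributions to the Bolthausen–Sznitman coalescent.
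4. **Fluctuations and shape.** Let $t_N\ge\theta_N$, and let $\mathrm{med}(t)$ be the median position. The process
$$r\mapsto\mathrm{med}(t_N+r\theta_N)-\mathrm{med}(t_N)-v_Nr\theta_N$$
converges in finite-dimensional distributions to the Lévy process $\mathcal L$ with $\log \mathbb Ee^{i\vartheta\mathcal L_1}=-i\vartheta(\Psi(1-i\vartheta)+\gamma)$. The empirical tail function at time $t_N$, centred at its median, converges uniformly in probability to the similarly centred minimal wave. This wave is $\varphi$ for MS and $(1+x_+)e^{-x_+}$ for the N-BBM.

**Corollary.** Consider the lattice model of [MS] in its diffusive regime, with jump rate $A$ in each direction and synchronization rate $B/N^2$. Its speed is $-\sqrt{AB}\,(v_N+O(N^{-1/3}))/N$, with $v_N$ as in part 1 for MS.

We do not treat general branching random walks or the noisy KPP equation.

### Method

We cut time into windows slightly shorter than $L^3$. In a typical window, an $L^1$ contraction shows that the bulk of the cloud is a travelling wave. We then test the system against a KPP wave of *subcritical* speed. Such a wave oscillates, and we tune its speed so that its first zero lies in the bulk, where selection acts. Selection then drops out to leading order, and we read off a stable law for the growth of each subpopulation.

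Several ingredients are borrowed. Product martingales go back to McKean and Neveu [Ne]. The sine weight and the functionals $Y,Z$ come from [BBS]. The function $\chi$ in Section 5 is the reproductive value of [HN].

## 2. Notation and tools

Put $\ell=(\log L)^2$ and $T_0=L^2\ell$. A *window* has length
$$T=\tau\theta_N,\qquad \tau\in[L^{-1/12},2L^{-1/12}].$$
We write $A\lesssim B$ or $A=\tilde O(B)$ if $|A|\le C\ell^CB$. A quantity is *negligible*, written $\mathfrak n$, if it is $O(L^{-k})$ for every $k$. An event holds *w.o.p.* if its complement has negligible probability. All estimates are for large $N$, uniformly in $\tau$ and in the initial configuration.

**Monotonicity.** Two copies with $x_{(j)}\le x'_{(j)}$ for all $j$ can be coupled so that this order persists. Relabel by rank after each event, and use the same increments and ranks in both copies. We allow some, but not all, positions to be $-\infty$. The leader never jumps back, so it dominates a Brownian motion. The system is also a subset of a branching Brownian motion.

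**Position and weights.** For $z\ge0$ let $\varpi(z)=1+\frac L\pi\sin\frac{\pi(z\wedge L)}L$. Define
$$S(x)=\log\sum_ie^{x_i},\qquad R(x)=\log\sum_ie^{x_i}\varpi(S-x_i),\qquad p_i=e^{x_i-R}\varpi(S-x_i).$$
Then $S\le R\le S+\log L$ and $\sum p_i=1$. Write $p(A)=\sum_{i\in A}p_i$. A configuration is **good** if $R\ge S+\frac12\log L$. In that case $\max p_i\le L^{-1/2}$.

**The standard frame.** Let $c(l)=2\sqrt{1-\pi^2/l^2}$, and set
$$I=(-\ell,L+2\ell),\quad J=(-\ell,3\ell),\quad \omega=\pi/|I|,\quad c=2\mu=c(|I|),$$
$$s(x)=\omega^{-1}\sin(\omega(x+\ell))\,1_I(x).$$
In Sections 2–6 we translate so that $R(X_0)=L$, and we subtract $ct$ from all positions.

Let $\rho_t$ be the empirical probability measure, and $u(t,x)=\rho_t(x,\infty)$. Let $\kappa_t$ be the law of the position that would be removed by an event at time $t$. Then $\kappa_t(x,\infty)=K(u(t,x))$, where
$$K(u)=1_{u=1}\ \text{(N-BBM)},\qquad K(u)=u^2\ \text{(MS)}.$$
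In both cases $K$ is nondecreasing and $K(u)\le u^2$. Put
$$h=e^{\mu x}u,\qquad k=e^{\mu x}K(u),\qquad Y=\langle\rho,e^{\mu x}\rangle=\mu\int_{\mathbb R}h,\qquad Z=\int hs.$$

If $\max x_i\le2L$, then $e^S/2N\le Y\le2e^S/N+\mathfrak n$. If $|S-L|\lesssim1$, then $\varpi(S-x_i)=s(x_i)+\tilde O(1)$, and so
$$Z=\frac{e^R}N+\tilde O(Y),\qquad \frac1N\sum_{i\in A}e^{\mu x_i}s(x_i)=\frac{e^R}Np(A)+\tilde O(Y).\tag{1}$$
In particular $Y_0,Z_0\lesssim L^3$. For a good start, $Y_0\le3L^{5/2}$ and $Z_0=L^3(1+\tilde O(L^{-1/2}))$.

**Itô's formula.** Let $\mathcal Ag=g''-cg'+g$, so that $\mathcal A(e^{\mu x}q)=e^{\mu x}(q''+\omega^2q)$. For a set $A$ of initial particles, let $\rho^A,\kappa^A$ be the parts of $\rho,\kappa$ carried by descendants of $A$. Then
$$d\langle\rho^A,g\rangle=\big(\langle\rho^A,\partial_tg+\mathcal Ag\rangle-\langle\kappa^A,g\rangle\big)dt+dM^g,\qquad d\langle M^g\rangle\le\tfrac2N\langle\rho+\kappa,g^2+g'^2\rangle dt.\tag{2}$$
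The martingale $M^g$ is linear in $g$ and is defined for Lipschitz $g$. A convex corner of $g$ adds a nondecreasing term to (2).

**Heat kernel.** Let $G_t$ be the Dirichlet kernel of $\partial_x^2+\omega^2$ on $I$. Thus $G_ts=s$ and $\|s\|_2^2=|I|^3/2\pi^2$. The standard Gaussian bound and the sine expansion give
$$\begin{aligned}G_t(x,z)&\le Cs(x)s(z)\,t^{-3/2}e^{-(x-z)^2/Ct}&&(t\le L^2),\\ \Big|\frac{\|s\|_2^2\,G_t(x,z)}{s(x)s(z)}-1\Big|&\le e^{-t/L^2}&&(t\ge L^2).\end{aligned}\tag{3}$$
Let $\Lambda(t)=(1+t)^{-3/2}+L^{-3}$. From (3) and the Green function of the interval we get
$$G_t(x,z)\le Cs(x)s(z)/L^3\qquad\text{if }t\ge L^2\text{ or }|x-z|\ge L/4,\tag{4}$$
$$\int_0^tG_r(x,z)\,dr\le Cs(x)\big(1+ts(z)/L^3\big),\tag{5}$$
$$\int_JG_t(x,z)\,dx\lesssim\Lambda(t)\qquad(z\in J),\tag{6}$$
$$\int_0^tG_r(x,z)\,dr=(x\wedge z)+\ell+\tilde O(\tau)\qquad(x,z\in J,\ L^2\le t\le T).\tag{7}$$
To see (7), note that the Green function of $\partial_x^2$ on $I$ is $(x\wedge z)+\ell+\tilde O(1/L)$. By (3), the factor $e^{\omega^2r}$ on $[0,L^2]$ changes the integral by $\tilde O(1/L)$. Later times contribute $\tilde O(\tau)$.

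**Stopping.** Let $\sigma=\inf\{t:Y_t\ge e^{\ell/2}\}$ and $\sigma_1=\inf\{t:X_{(1)}(t)\ge L\}$. A jump at most doubles $Y$. Hence for $t\le\sigma$,
$$X_{(1)}\le L+\ell,\qquad u(t,2\ell)\le e^{-\ell},\qquad \int_{2\ell}^\infty k+\langle\kappa,e^{\mu x}1_{x>2\ell}\rangle\le Ce^{-\ell/2}.\tag{8}$$
For $t>\sigma$ we redefine $k_t=0$ and $h_t=G_{t-\sigma}h_\sigma$ on $I$.

Apply (2) to $g(y)=\int_{-\ell}^ye^{\mu z}q(z)dz$, where $q$ is a Dirichlet eigenfunction of $I$ extended by zero. Before $\sigma$, the drift of $\int hq$ is
$$\int h(q''+\omega^2q)-\int kq+h(t,-\ell)q'(-\ell).$$
Write $(G*F)_t=\int_0^tG_{t-r}F_r\,dr$. For $t\le 2T$ we obtain, in $L^2(I)$,
$$h_t=G_th_0-(G*k)_t+\xi_t+\mathfrak n.\tag{9}$$
The last term comes from the boundary value $h(t,-\ell)\le e^{-\mu\ell}$. The noise $\xi_t(x)$ has mean zero. It is $M^g_{t\wedge\sigma}$ for $g(r,y)=\int_{-\ell}^ye^{\mu z}G_{t-r}(x,z)dz$.

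## 3. Estimates from an arbitrary configuration

Put $Q_t=N^{-1}\langle\rho_t+\kappa_t,e^{2\mu x}(s+2)^2\rangle$.

**Lemma 1.** W.o.p. $\sigma>2T$. For $t\le2T$,
$$\mathbb Eh_t\lesssim s+\mathfrak n\quad(t\ge L^2),\qquad \int_0^t\mathbb Eh_r\,dr\lesssim(Y_0+t)s+\mathfrak n.\tag{10}$$
For $1\le t\le T$,
$$\mathbb P(\sigma_1\le t)\lesssim\frac{Y_0+t}{L^3},\qquad \mathbb E\int_0^{t\wedge\sigma\wedge\sigma_1}Q_r\,dr\lesssim(Y_0+t)L^3.\tag{11}$$

*Proof.* The process $Z$ is nonnegative, its drift is at most $e^{-\mu\ell}$, and $Z_0\lesssim L^3$. By (8), $Y_\sigma\le1+Z_\sigma$. Optional stopping gives the first claim. Taking expectations in (9) and using (4) and (5) gives (10).

After $\sigma_1$, with probability bounded below, the leader stays above $L-1$ for one unit of time. This contributes at least $L^3/C$ to $\int dr\int_{L-2}^{L-1}h_r$. Since $s\lesssim1$ on $[L-2,L-1]$, the first bound in (11) follows from (10).

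The function $e^{\mu x}(s+2)$ is increasing, and $K(u)\le u$. Hence $Q\le CN^{-1}\int_{-\infty}^Lhe^{\mu x}(s+2)^2dx$ before $\sigma\wedge\sigma_1$. Now apply (10). ∎

**Lemma 2.** For each $t\in[2L^2,T]$, w.o.p.
$$|X_{(j)}(t)+\log j-L|\le C\ell\quad\text{for all }j\le Ne^{-5\ell},$$
and $|S(X_t)-L|+|R(X_t)-L|\le C\ell$. Moreover $\|R(X_t)-L\|_p\le C_p\ell$ for every $p<\infty$.

*Proof.* The upper bounds hold on $\{\sigma>t\}$. Comparison with one Brownian motion and with branching Brownian motion gives $\|R(X_t)-L\|_p\le C_pT$. So it suffices to prove the lower bound on $X_{(j)}$.

*Reduction.* Since $\sum_j1/j\le1+\log N$, some $j_0$ satisfies $x_{(j_0)}+\log j_0\ge L-\ell$. By monotonicity we may put $j_0$ particles at $x_{(j_0)}$ and the rest at $-\infty$. If $j_0>Ne^{-6\ell}$, discard the excess.

If $j_0<e^{6\ell}$, first run the system for time $20\ell$. The number $n$ of finite particles increases at rate at least $n/2$ while $n\le N/2$, so it exceeds $e^{6\ell}$ w.o.p. By a first moment bound, w.o.p. all these particles end within $C\ell$ of the starting point.

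Thus, at a cost $C\ell$ in position, we may start with between $e^{6\ell}$ and $Ne^{-6\ell}$ particles at one point $z_0$, the rest at $-\infty$, and take $t\in[L^2,T]$. In the standard frame of this configuration, $z_0\in[6\ell,L-6\ell]$ and $Y_0\ge L^2/3$.

*Second moment.* Let $G'$ be the Dirichlet kernel of $\partial_x^2+\omega^2$ on $(2\ell,L-2\ell)$. Its top eigenvalue is $\tilde O(L^{-3})$. Take an integer $z\in[3\ell,L-3\ell-1]$, and let $q_0\in[0,1]$ be a translate of a fixed smooth bump, supported in $(z,z+1)$.

Use (2) with $g(r,\cdot)=e^{\mu x}G'_{t-r}q_0$, extended by zero. Its corners are convex, and $\langle\rho_0,g(0)\rangle\ge1/CL$. Also
$$|g|+|g'|\le L^Ce^{\mu x}1_{(2\ell,L-2\ell)}.$$
Before $\sigma$, the killing term is negligible by (8). The quadratic variation is at most $L^Ce^{-2\mu\ell+\ell/2}$, which is negligible too. Hence w.o.p. $u(t,z)\ge L^{-2}e^{-z}$ for all these $z$. To finish, take $z=\lfloor(\log(N/j)-2\log L)\wedge(L-3\ell-1)\rfloor$. ∎

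**Lemma 3.** For every $t\ge L^{5/2}$, $\mathbb P(X_t\text{ is not good})\lesssim L^{-1/4}\le\tau^3$.

*Proof.* By (10), $\mathbb E[Y_t;t<\sigma]\lesssim L^2$ for $t\in[L^2,T]$.

First let $X_0$ be good and $t\in[2L^2,L^{5/2}]$. By (8) and (10), $\mathbb E\int_0^t\!\int ks\lesssim L^{5/2}$. By (11), $\mathbb P(\sigma_1\le t)\lesssim L^{-1/2}$, and the martingale part of $Z$ stopped at $\sigma_1$ has variance $\tilde O(L^{11/2})$. So, except with probability $\tilde O(L^{-1/2})$, we have $Z_t\ge L^3/2$ and $Y_t\le L^{5/2}/8$. By Lemma 2 and (1), $X_t$ is then good.

Now let $X_0$ be arbitrary. By Markov's inequality, $S(X_{T_0})\le L-\frac34\log L$ except with probability $\tilde O(L^{-1/4})$. In that case either $X_{T_0}$ is good, or $R$ has dropped by at least $\frac14\log L$. Repeat this $n=\lceil\ell\rceil$ times. Lemma 2 excludes a total drop of $\frac14\ell\log L$. Hence one of $X_{T_0},\dots,X_{nT_0}$ is good, except with probability $\tilde O(L^{-1/4})$.

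By the previous paragraph, $X_{(n+1)T_0}$ is good with the same error bound. Apply this from time $t-(n+1)T_0$. ∎

## 4. The bulk is a travelling wave

Define $x_0$ and $w$ as follows.

* N-BBM: $x_0=\log2\pi^2$ and $w(x)=(1+(x-x_0)_+)e^{-(x-x_0)_+}$.
* MS: $x_0=\log2\pi^2+1-b$ and $w(x)=\varphi(x-\log2\pi^2)$.

In both cases
$$(e^xw)''=e^xK(w),\qquad e^xw=2\pi^2(1+x-x_0)+O(x^2e^{-x})\quad(x\to\infty).\tag{12}$$
Put $W=e^{\mu x}w$ and $\delta_t=1_{t<\sigma}\int_J|h_t-W|$.

**Lemma 4.** If $X_0$ is good, then $\mathbb E\delta_t\lesssim\tau^{1/4}$ for $t\in[2T_0,T]$.

*Proof. Step 1: $\mathbb E\int_J|\xi_t|\lesssim\tau^{1/2}$ for $t\in[T_0,T]$.* Let $\xi'$ be the noise stopped also at $\sigma_1$. Split $G_{t-r}(x,z)$ according to whether $z\le L/3$.

For the part $z\le L/3$, use $\int G_r(x,z)^2dx\le C(1+r^{-1/2})$. The variance, integrated over $x\in J$, is at most $L^Ce^{2L/3}/N$. For the other part, (4) gives $|g|+|g'|\lesssim L^{-3}e^{\mu y}(s(y)+2)$, so its variance is $\tilde O(\tau)$ by (11). Thus $\mathbb E\int_J|\xi'_t|\lesssim\tau^{1/2}$.

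Since $h,k\ge0$, (9) shows that the negative part of $\xi_t$ is $\tilde O(1)$ on $J$. As $\mathbb E\xi_t=0$,
$$\mathbb E|\xi_t|=2\mathbb E(\xi_t)_-\le2\mathbb E|\xi_t'|+\tilde O(1)\,\mathbb P(\sigma_1\le T).$$
The last probability is $\tilde O(\tau)$ by (11).

*Step 2: the equation for $h-W$.* By (12), for $x\ge-\ell$,
$$e^xw(x)+\int_{-\ell}^\infty\big((x\wedge z)+\ell\big)e^zK(w(z))\,dz=2\pi^2(x+\ell)+e^{-\ell}w(-\ell).$$
Let $k_*=e^{\mu x}K(w)1_J$. By (7), $W+(G*k_*)_t=2\pi^2s+\tilde O(\tau)$ on $J$, for $t\in[T_0,T]$. By (3) and the value of $Z_0$, the function $G_th_0$ satisfies the same estimate.

Put $F_t=(k_t-k_*)1_J1_{t<\sigma}$, $\Theta=G*F$ and $\eta=h-W+\Theta$. Then (8), (9) and Step 1 give
$$\mathbb E\Big[1_{t<\sigma}\int_J|\eta_t|\Big]\lesssim\tau^{1/2}\qquad(T_0\le t\le T).\tag{13}$$

*Step 3: contraction.* The function $\Theta$ solves $\partial_t\Theta=\Theta''+\omega^2\Theta+F$ with zero data, and $s''+\omega^2s=0$. Let $0<\varepsilon<1$. Kato's inequality, applied to $\pm\Theta-\varepsilon s$, gives
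$$|\Theta|\le\varepsilon s+G*\bar F,\qquad \bar F=(F\operatorname{sgn}\Theta)_+1_{|\Theta|>\varepsilon s}.$$
Where $\bar F>0$, the monotonicity of $K$ forces $h-W$ to have the sign of $\Theta$. At such points $|\eta|=|h-W|+|\Theta|>\varepsilon s$, and $|F|\le\max(h,W)\le W+|\eta|$. Since $W\lesssim s+\mathfrak n$ on $J$, it follows that $\bar F\lesssim|\eta|/\varepsilon+\mathfrak n$.

Use this bound and (13) after time $T_0$. Before $T_0$, use $\bar F\le(h+W)1_J$ and (10). With (6), we get for $t\ge 2T_0$
$$\mathbb E\int_J|\Theta_t|\lesssim\varepsilon+\tau^{1/2}/\varepsilon+(Y_0+T_0)/L^3.$$
Take $\varepsilon=\tau^{1/4}$ and use (13) once more. ∎

We next measure how far the actual selection is from that of the wave. In MS,
$$\kappa^A=\frac1N\sum V_i\delta_{X_i},\qquad V_i=u(t,X_i)+u(t,X_i-),$$
where the sum runs over descendants of $A$. For the N-BBM, let $m_t$ be the leftmost position. Set $\mathcal E_t=0$ for $t\ge\sigma$, and for $t<\sigma$ set
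$$\mathcal E_t=\begin{cases}(1+e^{m_t})\min(1,|m_t-x_0|)&\text{(N-BBM)},\\[2pt] N^{-1}\sum_{X_i\le2\ell}e^{X_i}|V_i-2w(X_i)|&\text{(MS)}.\end{cases}$$

**Lemma 5.** If $X_0$ is good, then
$$\mathbb E\int_0^T\mathcal E_t\,dt\lesssim\tau^{1/16}T,\qquad \mathbb E\int_0^T\Lambda(T-t)\mathcal E_t\,dt\lesssim\tau^{1/16}.$$

*Proof.* Always $\mathcal E_t\lesssim1+\int_Jh_t$. By (10), $\mathbb E\int_0^{2T_0}\mathcal E_t\,dt\lesssim L^{5/2}$. It therefore suffices to show that $\mathbb E\int_t^{t+1}\mathcal E_r\,dr\lesssim\varepsilon:=\tau^{1/16}$ for $t\in[2T_0,T-1]$.

*MS.* Since $u$ is monotone and $e^x|w'|\lesssim1$ on $J$, we have $e^x|u(t,x\pm)-w(x)|\lesssim\varepsilon+\delta_t/\varepsilon$ on $[-\ell+1,2\ell]$ before $\sigma$. Smaller $x$ contribute negligibly. Apply Lemma 4.

*N-BBM.* Let $t<\sigma$, so that $m_t\le2\ell$. If $m_t>x_0+2\varepsilon$, integration over $[m_t-\varepsilon,m_t]$ gives $\delta_t\ge\varepsilon^3e^{m_t}/C$. Hence
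$$\mathcal E_t\le C\big(\varepsilon+\varepsilon^{-3}\delta_t+1_{m_t<x_0-2\varepsilon}\big).$$
Take a smooth $g$ with values in $[0,1]$, equal to $1$ left of $x_0-2\varepsilon$ and to $0$ right of $x_0-\varepsilon$, with $|\mathcal Ag|\le C\varepsilon^{-2}$. We have $\rho_t(-\infty,x_0-\varepsilon]\le C\delta_t/\varepsilon$. So (2) gives
$$\mathbb E\int_t^{t+1}1_{r<\sigma}\,g(m_r)\,dr\le C\varepsilon^{-3}\sup_{r\in[t,t+1]}\mathbb E\delta_r\lesssim\varepsilon.\qquad∎$$

## 5. A stable law over one window

**Lemma 6.** For large $l$, put $\omega_l=\pi/l$ and $\mu_l=c(l)/2$. The equation $\varphi_l''+c(l)\varphi_l'+\varphi_l(1-\varphi_l)=0$ has a solution on $\mathbb R$ with $\varphi_l\le1$, with $\varphi_l>0$ on $(-\infty,l-C]$, and with
$$\varphi_l(z)=e^{-\mu_lz}\Big(\frac{\sin\omega_l(z+b)}{\omega_l}+O(l^{-1}+e^{-z/2})\Big)\qquad(z\ge0).$$

*Proof.* Fix a large $z_1$. The unstable manifold of the saddle $(1,0)$ depends smoothly on the speed. So there is a solution that decreases from $1$ on $(-\infty,z_1]$, with $(\varphi_l,\varphi_l')(z_1)=(\varphi,\varphi')(z_1)+O(l^{-2})$. The function $q_l=e^{\mu_lz}\varphi_l$ satisfies
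$$q_l(z)=q_l(z_1)\cos\omega_l(z-z_1)+q_l'(z_1)\frac{\sin\omega_l(z-z_1)}{\omega_l}+\int_{z_1}^z\frac{\sin\omega_l(z-y)}{\omega_l}e^{-\mu_ly}q_l(y)^2dy.$$
For large $z_1$, a bootstrap gives $|q_l(z)|\le2z$ on $[z_1,\infty)$. Gronwall's inequality then gives $|q_l-q_\infty|\le Cl^{-2}z^3$, where $q_\infty=e^z\varphi$. Extending the integral to infinity yields
$$q_l(z)=(1+O(l^{-2}))\frac{\sin\omega_lz}{\omega_l}+(b+O(l^{-2}))\cos\omega_lz+O(e^{-z/2}).$$
All the claims follow. ∎

Let $\beta=b-x_0$, so that $a=\beta+\gamma$. Partition the initial particles into colours $A_1,\dots,A_d$, which are inherited. Let $f_j=p(A_j)$, and let $f'_j$ be the total weight of colour $j$ in $X_T$. Let $\Delta$ be the increment of $R$ over the window in the original frame, minus $c(L+\beta)T$.

**Proposition 7.** If $X_0$ is good and $\lambda_1,\dots,\lambda_d\in[\tau^3,\ell^2]$, then
$$\mathbb E\exp\Big(-e^\Delta\sum_j\lambda_j^{1+\tau}f'_j\Big)=\exp\Big(-\sum_j\lambda_jf_j\Big)+\tilde O(\tau^{17/16}).$$

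*Proof. The test functions.* Let $\chi=(x-x_0)e^x$ for the N-BBM, and $\chi=-w'e^{2x}/2\pi^2$ for MS. Put $\hat\chi=\chi-(x-x_0)e^x$, which vanishes for the N-BBM. For MS, differentiating the wave equation gives
$$\hat\chi''-2\hat\chi'+\hat\chi=2w\chi.\tag{14}$$
By (12), $\hat\chi$ and $\hat\chi'$ are $O(1+x^2)$ for $x\ge0$. They are $O((1+|x|)e^x)$ for $x\le0$.

For colour $j$, set
$$y_j=L-\log\lambda_j,\qquad l_j=y_j+\beta,\qquad y_j(t)=y_j+(c(l_j)-c)t=y_j+\tilde O(\tau),$$
$$\psi^j(t,x)=\varphi_{l_j}(y_j(t)-x)+e^{-y_j}\hat\chi(x).$$
This choice of $l_j$ puts the zero of the sine at $x_0$. Note that $e^{-y_j}\lesssim1/NL^3$. Lemma 6 gives the following for $t\le T$ and $x\le L+\ell$.

* (i) $-1/N\le\psi^j\le1+1/N$, and $|\psi^j|\le L^C(1+e^{\mu x})/N$.
* (ii) If $x\le2\ell$, then $\psi^j=e^{-y_j}\big(\chi(x)+\tilde O(\tau)e^x\big)+\mathfrak n/N$.
* (iii) If $|S-L|\lesssim1$ and $x\le S$, then
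$$\psi^j=e^{x-y_j(t)}\big(\varpi(S-x)+\tilde O(1)\big)+\tilde O(e^{-L}),\qquad(\psi^j)^2\lesssim e^{-L}(1+e^x).$$

Write $\psi_i$ for the function of particle $i$'s colour, evaluated at $(t,X_i)$. Let $\mathcal P_t=\prod_i(1-\psi_i)$, and let $\mathcal P^{(i)}$ be the product without its $i$-th factor. By (i), these products are bounded by $e$ in absolute value up to time $\sigma$.

*The drift.* Suppose $i$ splits and $i'$ is removed. The new value $\mathcal P^+$ satisfies $\mathcal P^+-\mathcal P=-\mathcal P\psi_i+\mathcal P^+\psi_{i'}$. So the drift of $\mathcal P$ is
$$-\sum_i\mathcal P^{(i)}(\partial_t\psi+\mathcal A\psi-\psi^2)_i+\sum_{\text{events}}(\text{rate})\,\mathcal P^+\psi_{i'}.\tag{15}$$
The function $\varphi_{l_j}(y_j(t)-x)$ solves $\partial_t\psi+\mathcal A\psi-\psi^2=0$ exactly. Removals above $2\ell$ contribute negligibly, by (i) and (8).

For the N-BBM, the first sum in (15) vanishes. By (ii), the second is $\tilde O(L^{-3})(\mathcal E_t+\tau e^{m_t})+\mathfrak n$.

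For MS, by (14) the bracket in the first sum equals $e^{-y_j}(2w\chi+(2-c)\hat\chi')$ plus quadratic terms. The quadratic terms sum to at most $L^C(1+Y)/N$. Particles above $2\ell$ contribute negligibly, by (8). The terms with $2-c$ contribute $\tilde O(L^{-5})$.

For the remaining particles, $|\psi_i|\le N^{-1/2}$. Also $|\mathcal P^+-\mathcal P|\le C(|\psi_i|+|\psi_{i'}|)$. So we may replace $\mathcal P^{(i)}$ and $\mathcal P^+$ by $\mathcal P$, at a cost $N^{-1/2}L^C(1+Y)$. By (ii), the drift is therefore
$$\mathcal P\sum_{X_i\le2\ell}e^{-y_{j(i)}}\Big[(V_i-2w(X_i))\chi(X_i)+\tilde O(\tau)e^{X_i}\Big]+\tilde O(L^{-5}).$$
Here $j(i)$ is the colour of $i$, and $|\chi|\lesssim e^x$ on $(-\infty,2\ell]$.

In both models, the drift before $\sigma$ is thus $\tilde O(L^{-3})(\mathcal E_t+\tau+\tau\int_Jh_t)$. Lemma 5 and (10) give
$$\mathbb E\mathcal P_{T\wedge\sigma}=\mathcal P_0+\tilde O(\tau^{17/16}).$$

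*The endpoints.* We have $|\mathcal P-e^{-\sum\psi_i}|\le C\sum\psi_i^2$. By (iii), $\mathcal P_0=\exp(-\sum\lambda_jf_j)+\tilde O(L^{-1/2})$. By (iii) and Lemmas 1 and 2, w.o.p.
$$\mathcal P_{T\wedge\sigma}=\exp\Big(-\sum_je^{R(X_T)-y_j(T)}f_j'\Big)+\tilde O\Big(\frac{1+Y_T}{L^3}\Big).$$
By (10), the error has mean $\tilde O(1/L)$. Finally, $c'(l)=2\pi^2l^{-3}+O(l^{-5})$, so
$$\begin{aligned}R(X_T)-y_j(T)&=\Delta+\log\lambda_j+\big(c(L+\beta)-c(l_j)\big)T\\&=\Delta+(1+\tau)\log\lambda_j+\tilde O(1/L).\qquad∎\end{aligned}$$

Let $\alpha=1/(1+\tau)$. Take independent stable variables $\mathcal S_j$ with $\mathbb Ee^{-\lambda\mathcal S_j}=e^{-f_j\lambda^\alpha}$. For a function $F$ on the simplex, put $\mathcal T_\alpha F(f)=\mathbb EF(\mathcal S/\sum_j\mathcal S_j)$.

**Corollary 8.** If $X_0$ is good, then up to errors $\tilde O(\tau^{17/16})$, for fixed $\vartheta$,
$$\mathbb E\Delta=\gamma\tau,\qquad\operatorname{Var}\Delta=\frac{\pi^2\tau}3,\qquad\mathbb Ee^{i\vartheta\Delta}=1-i\vartheta\tau\Psi(1-i\vartheta).$$
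For each fixed polynomial $F$, $\mathbb EF(f')=\mathcal T_\alpha F(f)+O(\tau^{21/20})$.

*Proof.* Let $r\in[1,2]^d$ and $\lambda\in[\tau^2,\ell]$. Proposition 7, with $\lambda_j=(\lambda r_j)^\alpha$, gives
$$\mathbb E\exp(-\lambda e^\Delta\, r\cdot f')=\mathbb E\exp(-\lambda\, r\cdot\mathcal S)+\tilde O(\tau^{17/16}).$$
By monotonicity in $\lambda$, this extends to all $\lambda>0$.

Let $\mathcal G$ be an independent standard Gumbel variable. With $\lambda=e^{-y}$, the display says that the distribution functions of
$$\Delta+\log(r\cdot f')+\mathcal G\qquad\text{and}\qquad\log(r\cdot\mathcal S)+\mathcal G$$
differ uniformly by $\tilde O(\tau^{17/16})$. Both variables are $O(\ell)$ w.o.p. and in every $L^p$; for the first, this is Lemma 2. So their moments and characteristic functions agree to the same order. For $r=(1,\dots,1)$ the second variable has the law of $(1+\tau)\mathcal G$. This gives the three formulas for $\Delta$.

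Subtracting the means for $r$ and for $(1,\dots,1)$ gives
$$\mathbb E\log(r\cdot f')-\mathbb E\log\Big(r\cdot\mathcal S\big/\textstyle\sum_j\mathcal S_j\Big)=\tilde O(\tau^{17/16})\quad\text{on }[1,2]^d.$$
Each derivative of the left side in $r$ is bounded independently of $N$. Interpolating between $C^0$ and $C^m$, with $m$ large, shows that any fixed derivative is $O(\tau^{21/20})$. The derivatives of $\log(r\cdot f)$ at $(1,\dots,1)$ are nonzero multiples of the monomials in $f$, and every nonconstant monomial arises. ∎

## 6. Weights predict frequencies

The next lemma lets us pass from the weights $p_i$ to uniform sampling.

**Lemma 9.** If $X_0$ is good, then $\rho^A_T(\mathbb R)-p(A)\to0$ in probability, uniformly in $X_0$ and $A$.

*Proof.* Fix a smooth $\iota$ with values in $[0,1]$ and compact support in $\{w<1\}$. We show that
$$\langle\rho_T^A,\iota\rangle\ge p(A)\int\iota|w'|-o_{\mathbb P}(1).\tag{16}$$
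Since $\int|w'|=1$, applying (16) to $A$ and to its complement proves the lemma.

Let $q(r,x)$ have initial value $e^{-\mu x}\iota$ and zero boundary values, and solve

* $\partial_rq=q''+\omega^2q-2wq$ on $I$, for MS;
* $\partial_rq=q''+\omega^2q$ on $(x_0,L+2\ell)$, for the N-BBM.

Extend $q$ by zero. In both cases $0\le q(r)\le G_rq(0)$. By (4), (6) and the local parabolic gradient estimate, $q+|q'|$ is $\tilde O(1)$ everywhere. It is $\tilde O(\Lambda(r))$ for $x\le2\ell$, and $\tilde O((s+2)/L^3)$ for $x\ge L/3$.

Apply (2) to $g(t,x)=e^{\mu x}q(T-t,x)$. For MS, remove the corner at $-\ell$ with a smooth cutoff; the cost is negligible because of the factor $e^{\mu x}$. For the N-BBM, the corner at $x_0$ is convex.

The martingale has $d\langle M^g\rangle\lesssim(L^{-6}Q_t+\mathfrak n)dt$, so it is $o_{\mathbb P}(1)$ by (11). The drift is $\tilde O(\Lambda(T-t)\mathcal E_t)+\mathfrak n$, so its integral is $o_{\mathbb P}(1)$ by Lemma 5. Hence
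$$\langle\rho_T^A,\iota\rangle\ge\langle\rho_0^A,e^{\mu x}q(T)\rangle+o_{\mathbb P}(1),$$
with equality for MS. Also, by (1), $L^{-3}\langle\rho_0^A,e^{\mu x}s\rangle=p(A)+\tilde O(L^{-1/2})$.

For the N-BBM, the sine expansion gives
$$q(T)=\frac{s+\tilde O(1)}{L^3}\Big(2\pi^2\int\iota(x)(x-x_0)e^{-x}dx+o(1)\Big).$$
The bracket is $\int\iota|w'|+o(1)$, which proves (16).

For MS, Duhamel's formula reads
$$q(T)=G_{T/2}q(T/2)-\int_{T/2}^TG_{T-r}(2wq(r))\,dr.$$
Here $q(r)\lesssim s/L^3$ and $\int ws^2\lesssim1$. By (3) and (5),
$$q(T)=L^{-3}\big(a_Ns+\tilde O(1+\tau s)\big)$$
for a number $a_N\lesssim1$ that does not depend on $A$. Thus $\langle\rho^A_T,\iota\rangle=a_Np(A)+o_{\mathbb P}(1)$. Taking $A$ to be all the particles and using Lemma 4 shows that $a_N\to\int\iota|w'|$. ∎

## 7. Proof of the theorem

We return to the original frame.

For fixed $N$, the recentred configuration satisfies Doeblin's condition. See [BT, Theorem 1.1], whose argument also applies to MS, and [GJM]. The increments of the leader over unit time have moments bounded uniformly in the configuration. It follows in the standard way that $v_N$, $D_N$ and
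$$H(x)=\lim_{t\to\infty}\big(\mathbb E_xX_{(1)}(t)-v_Nt\big)$$
exist, that $H-x_{(1)}$ is bounded for fixed $N$, and that $H(X_t)-v_Nt$ is a martingale. In the stationary regime,
$$v_Nt=\mathbb E[R(X_t)-R(X_0)],\qquad D_Nt=\mathbb E\big(H(X_t)-H(X_0)-v_Nt\big)^2.\tag{17}$$

### Speed

By Lemma 3, a stationary configuration is good except with probability $\tilde O(\tau^3)$. Lemma 2 and Corollary 8 give
$$v_NT=c(L+\beta)T+\gamma\tau+\tilde O(\tau^{17/16}).$$
Hence
$$v_N=c(L+\beta)+\frac{2\pi^2\gamma}{L^3}+\tilde O(L^{-3-1/192})=2-\frac{\pi^2}{(L+a)^2}+O(L^{-3-1/200}).$$

### Fluctuations and shape

Divide each of the finitely many time intervals involved into equal windows. There are $O(1/\tau)$ windows, so by Lemma 3 all of them start from good configurations with probability $1-o(1)$. Iterating the characteristic function in Corollary 8 gives a total error $\tilde O(\tau^{1/16})$. This proves the Lévy limit with $R$ in place of the median.

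Now consider a window ending at one of the observation times, in its standard frame. By Lemma 4 and the monotonicity of $u$, we have $\sup_x|u(T,x)-w(x)|\to0$ in probability. By Corollary 8, $R(X_T)=L+o_{\mathbb P}(1)$. So the shape converges, and
$$\mathrm{med}-R=w^{-1}(1/2)-L+o_{\mathbb P}(1).$$
This proves part 4.

### Genealogy

Let $\Pi$ be the Bolthausen–Sznitman coalescent. The partition $\Pi(r)$ has the law obtained by sampling from the normalized jumps of an $e^{-r}$-stable subordinator [BS, Pi]. Give its blocks independent colours with law $f$. The probability that individuals $1,\dots,n$ receive colours $j_1,\dots,j_n$ is then $\mathcal T_{e^{-r}}(f_{j_1}\cdots f_{j_n})$. In particular, the operators $\mathcal T_{e^{-r}}$ form a semigroup of sup-norm contractions on the finite-dimensional space of polynomials of degree at most $n$ on the simplex.

Fix $0<r_1<\dots<r_m$ and an integer $d$. At each time $t_N-r_i\theta_N$, give every particle an independent uniform mark in $\{1,\dots,d\}$. Marks are inherited, and a particle's colour is its list of marks. Divide the intervals between these times and $t_N$ into equal windows. With probability $1-o(1)$, all windows start from good configurations. The vector of colour weights then evolves as follows.

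* At a marking time, each weight splits into $d$ parts that are equal up to $o_{\mathbb P}(1)$, since $\max p_i\le L^{-1/2}$.
* Over a time $r\theta_N$, polynomials in the weights evolve by $\mathcal T_{e^{-r}}$ up to $o(1)$. Indeed, the errors in Corollary 8 sum to $O(\tau^{1/20})$, and $\alpha^{r/\tau}\to e^{-r}$.
* By Lemma 9, the colour frequencies at time $t_N$ equal the weights at the start of the last window, up to $o_{\mathbb P}(1)$.

So the colours of the sample converge in law to those obtained by giving independent uniform marks to the blocks of $\Pi(r_1),\dots,\Pi(r_m)$. Both for finite $N$ and in the limit, the marks identify these partitions except with probability at most $mn^2/d$. Letting $d\to\infty$ proves part 3.

### Diffusion constant

Here $t\to\infty$ before $N\to\infty$, so we must control the long-term effect of the configuration.

**Lemma 10.** $\sup(H-R)-\inf(H-R)\lesssim1$.

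*Proof for the N-BBM.* Let $x^*_j=\log(N/j)$ and
$$\Phi(x)=R(x)-\log N+H(x^*)-H(x).$$
The function $\Phi$ is bounded for fixed $N$. It is nonnegative by monotonicity, since $x_{(j)}+\log j\le R(x)$. Likewise $\Phi(x)\le C\ell$ if $x_{(j)}+\log j\ge R(x)-C\ell$ for *all* $j$.

Let $U$ be an independent uniform time in $[2T-1,2T]$. From any start, $X_U$ has this last property with probability at least $1/2$. Indeed, $X_T$ is good with high probability by Lemma 3. Lemma 2 handles $j\le Ne^{-5\ell}$. The second bound of Lemma 5 locates the leftmost particle, which handles the other $j$.

Since $H(X_t)-v_Nt$ is a martingale, Lemma 2 and part 1 give
$$\Phi(x)=\mathbb E_x\Phi(X_U)+\tilde O(1)\le\tfrac12\sup\Phi+\tilde O(1).$$
Hence $\sup\Phi\lesssim1$.

*Proof for MS.* Use the graphical construction. Each of $N$ lines carries a Brownian motion, and arrows $i\to j$ occur at rate $1/N$ for each ordered pair. A path follows lines and arrows, and its weight is the sum of the Brownian increments along it. Then $X_j(t)$ is the maximum, over paths ending at $(j,t)$, of the initial position plus the weight. Reversing time on $[T,T+t]$ shows that
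$$X_{(1)}(T+t)\overset{d}=\max_i\big(X_i(T)+\tilde X_i\big),$$
where $\tilde X$ is an independent copy of the system at time $t$, started with all particles at $0$. The vector $\tilde X$ is exchangeable.

We claim that $\|\operatorname{diam}\tilde X\|_2\le CL$, uniformly in $t$. The time for one line to connect to all others is a sum of independent exponentials with rates $n(N-n)/N$, $1\le n<N$. Its exponential moment of order $1/4$ is at most $CN$. In an interval of length at most $r$, the expected number of paths with absolute weight above $4r$ is at most $2Ne^{-3r}$. Looking at the last $r\wedge t$ units of time, we get $\mathbb P(\operatorname{diam}\tilde X>8r)\le CN^2e^{-r/4}$. This proves the claim.

Let $t\ge T$. By exchangeability and Jensen's inequality,
$$\mathbb E\max_i(X_i(T)+\tilde X_i)\le\mathbb ES(X_T)+\mathbb ES(\tilde X)-\log N.$$
For the lower bound, take $j=\lceil L\sqrt N\rceil$. The $j$ leading labels of $X_T$ and those of $\tilde X$ intersect, except with probability at most $e^{-L^2}$. By Lemma 2, w.o.p. the maximum is at least $R(X_T)+R(\tilde X)-\log N-C\ell$. It is always at least $R(X_T)+R(\tilde X)-3L-\operatorname{diam}\tilde X$. Therefore
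$$\mathbb E_xX_{(1)}(T+t)=R(x)+cT+\mathbb ER(\tilde X)-\log N+\tilde O(1),$$
uniformly in $x$ and $t\ge T$. Compare two starting points and let $t\to\infty$. ∎

Now run the stationary system for $n=\lceil\tau^{-17/16}\rceil$ windows, with increments $\Delta_1,\dots,\Delta_n$. Let $\mathcal F_{i}$ be the history up to time $iT$. By Lemmas 2 and 3 and Corollary 8,
$$\mathbb E\operatorname{Var}(\Delta_i\mid\mathcal F_{i-1})=\frac{\pi^2\tau}3(1+o(1)),\qquad\big\|\mathbb E[\Delta_i\mid\mathcal F_{i-1}]-\mathbb E\Delta_i\big\|_2\lesssim\tau^{17/16}.$$
So $\sum_i(\Delta_i-\mathbb E\Delta_i)$ is a martingale plus a term of $L^2$ norm $\tilde O(1)$. By (17) and Lemma 10,
$$\sqrt{D_NnT}=(1+o(1))\sqrt{\pi^2n\tau/3}+\tilde O(1).$$
Since $n\tau\ge\tau^{-1/16}$ grows like a power of $L$, the first term dominates. Thus
$$D_N\sim\frac{\pi^2}{3\theta_N}\sim\frac{2\pi^4}{3\log^3N}.$$
This completes the proof of the theorem. ∎

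### Proof of the corollary

Reflect the lattice model, and measure time in units $N^2/B$ and space in units $N\sqrt{A/B}$. It then has the graphical construction above, with random walks of step size $O(1/N)$ in place of the Brownian motions.

On each unit time interval, couple each walk to its Brownian motion by the Komlós–Major–Tusnády approximation, independently of the arrows. The largest discrepancy over the $N$ lines has mean $O(N^{-1/2})$. The expected number of paths using $m$ arrows in a unit interval is at most $N/m!$, so the largest such $m$ has mean $O(\log N)$. Hence the two speeds differ by $O(N^{-1/2}\log N)$. ∎
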